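# The lower bound theorem for polyhedral and cubical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the toric number $g_2$ is nonnegative for every closed connected polyhedral manifold and every Gorenstein\* lattice. This extends Kalai's 1987 lower bound theorem beyond convex polytopes. It proves Stanley's conjecture on Gorenstein\* lattices in degree two, and in full up to rank six. It also completes Ziegler's description of the cone of $f$-vectors of cellular 3-spheres. We then deduce Jockusch's cubical lower bound conjecture in all dimensions. The starting point is Stapledon's interpretation of relative $g$-polynomials as local invariants of the subdivision $F\mapsto F\vee v$.

## 1. Introduction

Let $\Lambda$ be a finite graded lattice with bottom $\hat0$ and top $\hat1$. Its elements are called *faces*. We put $\dim F=\operatorname{rank}F-1$ and $d=\dim\Lambda=\dim\hat1$. Faces of dimension $0,1,2,d-1$ are *vertices, edges, polygons* and *facets*. Faces other than $\hat1$ are *proper*. We identify a face $F$ with the lattice $[\hat0,F]$ and write $E/F$ for the lattice $[F,E]$.

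Call $\Lambda$ **normal** if every interval of length 2 has four elements and every open interval of length at least 3 is connected. Examples are:

- all Gorenstein\* (Eulerian and Cohen–Macaulay) lattices;
- face lattices of closed connected *polyhedral manifolds*, meaning regular CW manifolds in which any two cells meet in a common, possibly empty, face;
- face lattices of simplicial normal pseudomanifolds.

Let $f_i$ be the number of $i$-dimensional faces, and let $|G|$ be the number of sides of a polygon $G$. Put
$$g_1(\Lambda)=f_0-d-1,\qquad g_2(\Lambda)=f_1+\sum_{G}(|G|-3)-df_0+\binom{d+1}2 .$$
The counts include $\hat 1$, so $g_2=0$ for normal lattices with $d\le2$. For Eulerian lattices, $g_1$ and $g_2$ are coefficients of Stanley's toric $g$-polynomial [St, Br].

### Previous results

The inequality $g_2\ge0$ was known in two main cases.

- **Simplicial complexes.** Here it is the lower bound theorem, due to Barnette [Ba] for manifolds and to Fogelsanger [Fo] and Tay [Ta] for normal pseudomanifolds. For simplicial spheres the whole $g$-theorem is now known [Ad, PP].
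- **Convex polytopes.** Kalai [Ka] deduced it from Whiteley's rigidity theorem [Wh]. All toric $g$-numbers of polytopes are nonnegative [St, Kr]. They also satisfy Kalai's monotonicity $g(P)\ge g(F)\,g(P/F)$ [BM, Br].

Stanley conjectured in 1987 that the toric $g$-vector of every Gorenstein\* lattice is an M-sequence, and in particular nonnegative [St, Conjecture 4.2(c,d)]. Billera and Nevo [BN] verified this for a family of Bier spheres. In general, $g_2\ge0$ was open even for polyhedral 3-spheres. Ziegler [Zi] identified a consequence of it as the one missing inequality for their cone of $f$-vectors; see also [BZ].

Jockusch [Jo] conjectured in 1993 that cubical $d$-polytopes satisfy $f_1\ge\frac{d+1}2f_0-2^{d-1}$. This does not follow from $g_2\geq 0$. It was known in low dimensions, $d\le5$ (see [Kl, AKN]), and Kalai, Nevo and Novik [KNN] obtained partial results using bipartite rigidity.

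### New results

**Theorem 1.1.** Every normal lattice satisfies $g_2(\Lambda)\ge0$. Moreover, for every face $F$,
$$g_2(\Lambda)\ \ge\ g_2(F)+g_1(F)\,g_1(\Lambda/F)+g_2(\Lambda/F).$$

The bound $g_2\ge0$ is attained by stacked polytopes. Connectivity is needed: two disjoint boundaries of 4-simplices give an Eulerian lattice with $g_2=-10$.

**Corollary 1.2.** For every normal lattice, $(1,g_1,g_2)$ is an M-sequence. Hence Stanley's conjecture holds for all Gorenstein\* lattices of rank at most 6.

**Corollary 1.3.** Let $f_{03}$ be the number of vertex–facet incidences. Every polyhedral 3-sphere satisfies
$$f_{03}\ge3(f_0+f_3)-10,\qquad 2(f_1+f_2)\ge5(f_0+f_3)-10 .$$
Consequently, the closed cone with apex $(5,10,10,5)$ spanned by the $f$-vectors of polyhedral 3-spheres is given by Euler's relation together with
$$f_0\ge5,\quad f_3\ge5,\quad f_1\ge2f_0,\quad f_2\ge2f_3,\quad 2(f_1+f_2)\ge5(f_0+f_3)-10 .$$

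**Theorem 1.4.** Let $\Lambda$ be a normal lattice of dimension $d\ge3$ whose facets are combinatorial cubes. Then
$$f_1\ge\tfrac{d+1}2f_0-2^{d-1}.$$
More generally, $2^if_i\ge\binom di f_0+c_i(f_0-2^d)$ for $1\le i\le d-1$, where $c_i=\binom{d-1}{i-1}$ for $i\le d-2$ and $c_{d-1}=d-2$. Stacked cubical polytopes attain all these bounds.

We make no claim about the toric or cubical $g_k$ for $k\ge3$.

### The idea

Stapledon [Sp, Theorem 1.5 and Corollary 1.6] regards an Eulerian lattice as the mapping cylinder of the formal subdivision $X\mapsto X\vee F$, for a nonempty face $F$. He proves that
$$g(\Lambda)=\sum_{E\ge F}\Delta\ell(E)\,g(\Lambda/E),\tag{1}$$
where $\Delta\ell(E)$ records the successive differences of the local $h$-vector of the subdivision over $E$. For polytopes, $\Delta\ell(E)$ is the relative $g$-polynomial of Braden and MacPherson [BM]. So relative $g$-polynomials are local invariants of a subdivision that exists without any convex realization. Joins with a fixed element were also used by Ehrenborg and Karu [EK] for the $\mathbf{cd}$-index.

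We take $F$ to be a vertex and prove a weighted inequality version of the degree-two part of (1), namely Lemma 4.5. Its terms with $E\neq\hat1$ are handled by induction on dimension. The term with $E=\hat1$ is a problem of the same weighted kind, so we decompose it again at a neighbouring vertex, and continue until nothing is left.

Sweeping through vertex stars follows Gromov [Gr] and Kalai [Ka]. The weights imitate the degrees of freedom in Whiteley's proof. The proof of Theorem 1.1 uses only counting and Euler's formula.

## 2. Normal lattices

Intervals and duals of normal lattices are normal. We write $H\lessdot E$ if $E$ covers $H$. The symbol $[\mathcal P]$ is $1$ if the statement $\mathcal P$ holds and $0$ otherwise.

**Lemma 2.1.** Let $\Lambda$ be normal.

1. If $H\le J<K$, then some cover of $H$ lies below $K$ but not below $J$.
2. Every face $H$ has at least $d-\dim H$ covers.
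3. If $d\ge1$, the graph of $\Lambda$ is simple and connected. So is the graph in which two facets are adjacent when they share a $(d-2)$-face.

*Proof.* (1) We may assume $J\lessdot K$, and we use induction on $\dim J$. If $J=H$, take $K$. Otherwise choose $J_1$ with $H\le J_1\lessdot J$, and let $K_1\ne J$ be the other element strictly between $J_1$ and $K$. By induction some cover of $H$ lies below $K_1$ but not below $J_1=J\wedge K_1$. This cover does not lie below $J$.

(2) Apply (1) to each step of a maximal chain from $H$ to $\hat1$. The covers obtained are distinct.

(3) An edge is the join of its two ends, so the graph is simple. Connectivity is clear for $d=1$. For $d\ge2$, every face in $(\hat0,\hat1)$ has a nonempty connected graph by induction, and $(\hat0,\hat1)$ is connected. Hence the graph of $\Lambda$ is connected. The second claim is dual. ∎

Thus a normal lattice of dimension 2 is a polygon with at least three sides. A normal lattice of dimension 3 is the face lattice of a regular cell decomposition of a closed connected surface, in which all vertices have degree at least three. If this surface has Euler characteristic $\chi$, then
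$$g_2=6-3\chi\ge0.\tag{2}$$

## 3. A lemma on surfaces

The next lemma plays the role of Cauchy's rigidity theorem.

Consider a normal lattice of dimension 3 and a set $N$ of its edges. Call its vertices and polygons *nodes*. For a node $x$, let $\deg x\ge3$ be the number of edges incident with $x$, and let $n(x)$ be the number of these that lie in $N$. Put
$$\nu_N(x)=\min\{\deg x-3,\ n(x)\},\qquad \psi(N)=\sum_x\nu_N(x)-|N|.$$

**Lemma 3.1.** Suppose that a vertex $v$, and $k$ of the polygons containing $v$, are incident with no edge of $N$. Then $\psi(N)\ge\min\{0,k-3\}$.

*Proof.* Let $B$ be the set of nodes with $\deg x-n(x)\ge3$. It contains $v$ and the $k$ given polygons. Each edge $e$ is incident with four nodes; let $b(e)$ of them lie in $B$. We have
$$\nu_N(x)=\deg x-3-[x\in B]\,(\deg x-n(x)-3),\qquad \sum_x(\deg x-3)=f_1-3\chi.$$
Therefore
$$\psi(N)=3|B|-3\chi-\sum_{e\notin N}(b(e)-1)\ \ge\ 3|B|-3\chi-\sum_e\max\{b(e)-1,0\}.\tag{3}$$

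Join the centre of each polygon to its vertices by arcs. This draws a simple bipartite graph $R$ on the set of nodes. It cuts the surface into quadrilaterals $Q_e$, one for each edge $e$, and the corners of $Q_e$ are the nodes incident with $e$. The lattice property gives two facts.

- Every 4-cycle of $R$ bounds some $Q_e$. Indeed, if distinct vertices $w,w'$ both lie in distinct polygons $G,G'$, then $w\vee w'=G\wedge G'$ is an edge.
- Two opposite corners of $Q_e$ determine $e$, and their only common neighbours in $R$ are the other two corners.

Form a graph $\Gamma$ on the surface as follows. Start with the subgraph of $R$ induced on $B$. Whenever the corners of $Q_e$ lying in $B$ are exactly two opposite ones, join them through a new node inside $Q_e$. Let $o$ be the number of new nodes, let $p=|B|+o$, and let $a$ be the number of arcs of $\Gamma$. Let $q$ be the number of edges $e$ with $b(e)=4$.

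The graph $\Gamma$ is simple and bipartite. By the two facts, each of its 4-cycles bounds one of the $q$ quadrilaterals with all corners in $B$.

The number $\max\{b(e)-1,0\}$ equals the number of sides of $Q_e$ lying in $\Gamma$, with two exceptions. It is one less if $b(e)=4$, and one more if $Q_e$ contains a new node. Each arc of $R$ lies on two quadrilaterals, so the last sum in (3) is $2(a-2o)-q+o$. Hence
$$\psi(N)\ge3p-2a+q-3\chi.\tag{4}$$

Let $r$ be the number of complementary regions of $\Gamma$ that are open discs. All other regions have nonpositive Euler characteristic, so $\chi\le p-a+r$. By (4),
$$\psi(N)\ge a+q-3r.$$
The boundary walks of the disc regions have even lengths, with total at most $2a$. Suppose that every disc region other than the $q$ quadrilaterals has boundary length at least 6. Then $2a\ge6r-2q$, and so $\psi(N)\ge0$.

Otherwise some other disc region $D$ has a boundary walk of length at most 4. There are two cases.

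- The walk is a 4-cycle. It then bounds some $Q_e$, and the sphere $\overline D\cup Q_e$ is the whole surface. So $\Gamma$ is a 4-cycle and $k\le2$. Now (4) gives $\psi(N)\ge12-8+1-6=-1\ge k-3$.
- The walk runs around a tree with at most two arcs, passing along both sides of each arc. Then $\overline D$ is open and closed, so it is the whole surface. So $\Gamma$ is this tree and $k\le a$. Now (4) gives $\psi(N)\ge3(a+1)-2a-6\ge k-3$. ∎

## 4. The main inequality

### States

A **state** on a normal lattice consists of:

- a set of vertices, called *free*;
- a face $\kappa(w)\ge w$ for every vertex $w$, with $\kappa(w)=w$ if $w$ is free;
- a set $N$ of edges, called *loose*, such that $e\not\le\kappa(w)$ whenever $e\in N$ and $w$ is an end of $e$.

For a face $F\ge w$ put
$$\delta_w(F)=\begin{cases}\dim F&\text{if $w$ is free},\\ [F\not\le\kappa(w)]&\text{otherwise.}\end{cases}$$
Thus $\delta_w(F)=0$ exactly when $F\le\kappa(w)$, and $\delta_w$ increases by $0$ or $1$ along each cover relation. If $e,e'$ are the two edges of a polygon $G$ at $w$, then $e\vee e'=G$, so
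$$\delta_w(G)\le\delta_w(e)+\delta_w(e').\tag{5}$$

For an edge $e=ww'$, and for a polygon $G$ with $n(G)$ loose edges, put
$$s(e)=\delta_w(e)+\delta_{w'}(e)-[e\in N],\qquad s(G)=\min\{|G|-3,\ n(G)\}.$$
Put $s(F)=0$ for all other faces. The **surplus** of the state is
$$\Phi=\sum_Fs(F)-\sum_w\delta_w(\hat1).$$
Informally, $\delta_w(F)$ counts the degrees of freedom that $w$ still has along $F$, and $s(F)$ counts the constraints that $F$ can still impose.

A state restricts to a face $E$ by replacing $\kappa(w)$ with $\kappa(w)\wedge E$. This does not change $\delta_w(F)$ or $s(F)$ for $F\le E$.

A vertex $v$ is **settled** if $\delta_w(F)=0$ for every proper face $F\ge v$ and every vertex $w$ of $F$.

**Theorem 4.1.** On a normal lattice of dimension $d\ge3$, every state with a settled vertex has $\Phi\ge0$.

**Lemma 4.2.** Theorem 4.1 holds for $d=3$.

*Proof.* For any state in dimension 3 and any vertex $w$, we claim that
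$$\sum_{\text{edges }e\,\ge\, w}\delta_w(e)-\delta_w(\hat1)\ \ge\ \nu_N(w).\tag{6}$$
If $w$ is free, the left side is $\deg w-3$. If $\kappa(w)=\hat1$, both sides vanish. Otherwise the proper face $\kappa(w)$ contains at most two edges at $w$, so the left side is at least $(\deg w-2)-1$. This proves (6).

Summing (6) over $w$ gives $\Phi\ge\psi(N)$. No loose edge is incident with a settled vertex $v$ or with a polygon containing $v$. Lemma 3.1, with $k=\deg v\geq 3$, gives $\psi(N)\ge0$. ∎

### Local terms

Fix a state and a vertex $v$. For a vertex $w$ write $\hat w=w\vee v$, and call $w$ *far* if $\dim\hat w\ge2$. Every vertex is $v$, a neighbour of $v$, or far. For $E\ge v$ with $\dim E\ge2$ define
$$\lambda(E)=\sum_{F\vee v=E}s(F)\;-\sum_{\hat w=E}\delta_w(E)\;-\sum_{\substack{w\text{ far}\\ \hat w\lessdot E}}\bigl(\delta_w(E)-\delta_w(\hat w)\bigr).\tag{7}$$
This depends only on the restriction of the state to $E$. As Section 5 shows, for $\dim E\ge4$ it is a weighted version of the coefficient of $t^2$ in $\Delta\ell(E)$.

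**Lemma 4.3.** Let $d\ge3$. There is a state with surplus $\Phi'\le\lambda(\hat1)$ in which $v$ and all previously settled vertices are settled.

*Proof.* Leave the vertices with $\hat w=\hat1$ unchanged. Declare every other vertex non-free, and for such a vertex put
$$\kappa'(w)=\begin{cases}\hat w&\text{if $\hat w$ is a facet and }\kappa(w)\le\hat w,\\ \hat1&\text{otherwise.}\end{cases}$$
Delete from $N$ every edge that lies below $\kappa'(w)$ for one of its ends $w$.

Now $v$ is settled. Since $\delta'\le\delta$, settled vertices remain settled. We also have $s'\le s$; for an edge deleted from $N$, note that $s'(e)\le1=s(e)$. Since $v$ is settled, $s'(F)=0$ unless $F\vee v=\hat1$. Hence
$$\sum_Fs'(F)\le\sum_{F\vee v=\hat1}s(F).$$

If $\hat w=\hat1$, then $\delta'_w(\hat1)=\delta_w(\hat1)$. If $\hat w$ is a facet and $\delta_w(\hat1)-\delta_w(\hat w)=1$, then either $w$ was free or $\kappa(w)=\hat w$. In both cases $\delta'_w(\hat1)=1$. So $\sum_w\delta'_w(\hat1)$ is at least the total subtracted in (7) for $E=\hat1$. ∎

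### The state on the vertex figure

In this subsection we assume that $\kappa(v)=\hat1$. In particular, no edge at $v$ is loose.

The vertices of $\Lambda/v$ are the edges $vu$. Declare $vu$ free if $u$ is free. If $u$ is not free, put $\bar\kappa(vu)=\kappa(u)$ when $v\le\kappa(u)$, and $\bar\kappa(vu)=\hat1$ otherwise. In all cases
$$\bar\delta_{vu}(F)=\delta_u(F)-\delta_u(vu)\qquad\text{for }F\ge vu.\tag{8}$$

The edges of $\Lambda/v$ are the polygons $G\ge v$. Deleting $v$ from the boundary of $G$ leaves a path $P_G$ with $|G|-2$ edges, which joins two neighbours $u,u'$ of $v$. Declare $G$ loose, written $G\in\bar N$, if all three of the following hold:

- $\bar\delta_{vu}(G)=\bar\delta_{vu'}(G)=1$;
- every edge of $P_G$ is loose;
- every inner vertex of $P_G$ is free.

This defines a state on $\Lambda/v$. We denote its functions by $\bar\delta,\bar s$ and its surplus by $\bar\Phi$.

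**Lemma 4.4.** If $E\ge v$ and $\dim E\in\{2,3\}$, then $\lambda(E)\ge\bar s(E)$.

*Proof.* **Dimension 2.** Let $E=G$, and let $e,e'$ be the edges of $P_G$ at $u,u'$. They coincide if $G$ is a triangle. Let $\varepsilon=1$ if all edges of $P_G$ are loose, and $\varepsilon=0$ otherwise. Then $s(G)-n(G)=-\varepsilon$, so
$$\lambda(G)=\delta_u(e)+\delta_{u'}(e')-\varepsilon+\sum_{w}\bigl(\delta_w(e_w)+\delta_w(e'_w)-\delta_w(G)\bigr).$$
Here $w$ runs over the inner vertices of $P_G$, and $e_w,e_w'$ are the edges of $G$ at $w$. By (5), each summand is nonnegative. By (5) and (8), $\delta_u(e)\ge\bar\delta_{vu}(G)$, and likewise for $u'$. This proves the claim if $\varepsilon=0$.

If $\varepsilon=1$, then $\lambda(G)\ge1$, so we may assume $\bar s(G)=2$. Then $\bar\delta_{vu}(G)=\bar\delta_{vu'}(G)=1$ and $G\notin\bar N$. Hence some inner vertex is not free. Its summand equals $1$, and so $\lambda(G)\ge2$.

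**Dimension 3.** Restrict the state to $E$. Suppose that $m$ polygons of $E$ contain $v$ and that $j$ of them lie in $\bar N$. Then $\bar s(E)=\min\{m-3,j\}$.

Call an edge $e$ *interior* if $e\vee v=E$. Every other edge of $E$ either contains $v$ or lies on exactly one path $P_G$. Let $M^\circ$ be the set of loose interior edges. Let $M\subseteq N$ consist of $M^\circ$ and the edges of the $j$ paths $P_G$ with $G\in\bar N$.

For a vertex $w\ne v$ of $E$, let $\beta(w)$ be the sum of $\delta_w(e)$ over the interior edges $e$ at $w$, minus the amount subtracted for $w$ in (7). Then
$$\lambda(E)=\sum_{G\not\ge v}s(G)+\sum_{w\ne v}\beta(w)-|M^\circ|.\tag{9}$$
We check that $\beta(w)\ge\nu_M(w)$.

- *Suppose $\hat w=E$.* All edges at $w$ are interior, so (6) gives $\beta(w)\ge\nu_N(w)\ge\nu_M(w)$.
- *Suppose $\hat w=G$ is a polygon.* There are $\deg w-2$ interior edges at $w$. If $\delta_w(E)-\delta_w(G)=1$, then $w$ is free or $\kappa(w)=G$, and so $\beta(w)=\deg w-3$. Otherwise nothing is subtracted and $w$ is not free, so $G\notin\bar N$. Then every edge of $M$ at $w$ is interior and contributes $1$ to $\beta(w)$.
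- *Suppose $w$ is a neighbour of $v$.* There are $\deg w-3$ interior edges at $w$, and nothing is subtracted. If one of the two polygons containing $vw$ lies in $\bar N$, then by (8) either $w$ is free or $v\le\kappa(w)\ne E$. In both cases no interior edge lies below $\kappa(w)$, so $\beta(w)=\deg w-3$. If neither polygon lies in $\bar N$, then every edge of $M$ at $w$ is interior and contributes $1$ to $\beta(w)$.

We also have $\nu_M(v)=0$ and $s(G)\ge\nu_M(G)$. For a polygon $G\ge v$,
$$\nu_M(G)-|M\cap P_G|=-[G\in\bar N].$$
Hence (9) gives $\lambda(E)\ge\psi(M)+j$. Lemma 3.1 applies to $M$ with $k=m-j$, so
$$\lambda(E)\ge j+\min\{0,m-j-3\}=\bar s(E).\qquad∎$$

The next lemma is our weighted form of Stapledon's formula (1).

**Lemma 4.5.** If $\kappa(v)=\hat1$, then
$$\Phi\ \ge\ \bar\Phi+\sum_{E\ge v,\ \dim E\ge4}\lambda(E).$$

*Proof.* For each far vertex $w$ we have
$$\delta_w(\hat1)\le\delta_w(\hat w)+\sum_{E\gtrdot\hat w}\bigl(\delta_w(E)-\delta_w(\hat w)\bigr).$$
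If $w$ is free, this is Lemma 2.1(2). Otherwise the only nontrivial case is $\hat w\le\kappa(w)<\hat1$. In that case Lemma 2.1(1) gives a cover of $\hat w$ that is not below $\kappa(w)$.

We also have $\delta_v(\hat1)=0$, and $s(vu)=\delta_u(vu)$ for each neighbour $u$ of $v$. Grouping the faces $F$ according to $F\vee v$ and using (8), we obtain
$$\Phi\ \ge\sum_{E\geq v,\ \dim E\ge2}\lambda(E)-\sum_{u}\bar\delta_{vu}(\hat1).$$
The faces $E\ge v$ of dimension 2 and 3 are the edges and polygons of $\Lambda/v$. The claim now follows from Lemma 4.4. ∎

### Proof of Theorem 4.1

We use induction on $d$, starting from Lemma 4.2. For fixed $d\ge4$ we use induction on the number of unsettled vertices.

Every edge lies in two distinct facets, and their join is $\hat1$. So every neighbour $v$ of a settled vertex has $\kappa(v)=\hat1$. If all vertices are settled, it follows that $\delta$ and $s$ vanish, and $\Phi=0$.

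Otherwise, since the graph is connected, some unsettled vertex $v$ is adjacent to a settled vertex $v_0$. Then $\kappa(v)=\hat1$, and Lemma 4.5 applies. We show that each term on its right side is nonnegative.

- By (8), the vertex $vv_0$ of $\Lambda/v$ is settled. So $\bar\Phi\ge0$ by induction on $d$.
- If $4\le\dim E<d$, apply Lemma 4.3 to the restriction of the state to $E$. Induction on $d$ gives $\lambda(E)\ge0$.
- By Lemma 4.3, $\lambda(\hat1)\ge\Phi'$ for a state on $\Lambda$ with fewer unsettled vertices. The second induction gives $\Phi'\ge0$.

Hence $\Phi\ge0$. ∎

## 5. Relative $g$-polynomials and the proof of Theorem 1.1

For a normal lattice put $\gamma(\Lambda)=1+g_1t+g_2t^2\in\mathbb Z[t]/(t^3)$. Following [BM], define $\gamma(\Lambda,F)$ recursively, for all normal lattices $\Lambda$ and faces $F$, by
$$\gamma(\Lambda)=\sum_{E\ge F}\gamma(E,F)\,\gamma(\Lambda/E).\tag{10}$$
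Then $\gamma(F,F)=\gamma(F)$ and $\gamma(E,\hat0)=[E=\hat0]$. For Eulerian lattices and $F\ne\hat0$, formula (1) identifies $\gamma(E,F)$ with $\Delta\ell(E)$ modulo $t^3$.

**Theorem 5.1.** The coefficients of $\gamma(\Lambda,F)$ are nonnegative for every normal lattice $\Lambda$ and every face $F$.

*Proof.* **Step 1: $F=v$ is a vertex.** Use the state in which all vertices are free and all edges are loose. Then $s(e)=1$ for every edge and $s(G)=|G|-3$ for every polygon. Also $\lambda(G)=1$ for every polygon $G\ge v$.

For $E>v$, let $i(E)$ be the number of far vertices $w$ with $\hat w=E$, and put
$$c(E)=\begin{cases}0&\text{if }\dim E\le2,\\ \lambda(E)-g_1(E/v)&\text{if }\dim E=3,\\ \lambda(E)&\text{if }\dim E\ge4.\end{cases}$$
Let $v$ have $m$ neighbours, and let $z$ be the number of far vertices. Since $f_0=1+m+z$,
$$g_1(\Lambda)=g_1(\Lambda/v)+\sum_Ei(E).\tag{11}$$

Now sum (7) over $E$. The total subtracted for a far vertex $w$ is $\dim\hat w$ plus the number of covers of $\hat w$, which equals $d+g_1(\Lambda/\hat w)$. Hence
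$$f_1+\sum_G(|G|-3)=m+\sum_E\lambda(E)+dz+\sum_Ei(E)\,g_1(\Lambda/E).$$
By definition,
$$g_2(\Lambda/v)=\sum_{E\geq v,\ \dim E=2}1+\sum_{E\geq v,\ \dim E=3}g_1(E/v)-(d-1)m+\binom d2.$$
Combining these two equations gives
$$g_2(\Lambda)=g_2(\Lambda/v)+\sum_Ei(E)\,g_1(\Lambda/E)+\sum_Ec(E).\tag{12}$$

Equations (11) and (12) hold for every pair $(\Lambda,v)$, and $i(E)$ and $c(E)$ depend only on $(E,v)$. Comparing with (10), we conclude that $\gamma(v,v)=1$ and
$$\gamma(E,v)=i(E)\,t+c(E)\,t^2\qquad\text{for }E>v.$$
If $\dim E=3$, then (12) applied to $E$ gives $c(E)=g_2(E)$, which is nonnegative by (2). If $\dim E\ge4$, then $c(E)\ge0$ by Lemma 4.3 and Theorem 4.1 applied to $E$.

**Step 2: general $F$.** We use induction on $\dim\Lambda$. The case $F=\hat0$ is clear, so choose a vertex $v\le F$. We claim that for all $H\ge F$,
$$\gamma(H,F)=\sum_{v\le E\le H}\gamma(E,v)\,\gamma\bigl(H/E,\ (E\vee F)/E\bigr).\tag{13}$$
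Let $\rho(H)$ denote the right side. For any $K\ge F$, apply (10) first in each $K/E$ and then in $K$. This gives
$$\sum_{F\le H\le K}\rho(H)\,\gamma(K/H)=\sum_{v\le E\le K}\gamma(E,v)\,\gamma(K/E)=\gamma(K).$$
So $\rho$ satisfies the recursion (10), which proves (13). In (13), the first factors have nonnegative coefficients by Step 1, and the second factors do by induction. ∎

**Proof of Theorem 1.1.** Taking $F=\hat1$ in Theorem 5.1 shows that $\gamma(\Lambda)$ has nonnegative coefficients. Hence so does every term of (10). Keeping only the term $E=F$ gives $\gamma(\Lambda)\ge\gamma(F)\,\gamma(\Lambda/F)$ coefficientwise. ∎

**Proof of Corollary 1.2.** We have $g_1,g_2\ge0$, so it remains to show that $g_2\le\binom{g_1+1}2$. An edge is the join of its ends, and a polygon is the join of the ends of any of its diagonals. So the edges and diagonals are distinct pairs of vertices. A polygon $G$ has at least $|G|-3$ diagonals. Hence
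$$g_2\le\binom{f_0}2-df_0+\binom{d+1}2=\binom{g_1+1}2 .$$
In rank at most 6, the toric $g$-polynomial has degree at most 2. ∎

**Proof of Corollary 1.3.** The number $f_{13}$ of edge–facet incidences equals $\sum_G|G|$. Euler's formula for the facets gives $f_{13}=f_{03}+2f_2-2f_3$. Using $f_0-f_1+f_2-f_3=0$, we get
$$g_2=f_{03}-3(f_0+f_3)+10,$$
which proves the first inequality.

Each vertex of a facet lies in at least three edges of that facet, so $2f_{13}\ge3f_{03}$. Therefore
$$f_{03}\le4(f_2-f_3)=2(f_1+f_2)-2(f_0+f_3),$$
and the second inequality follows.

Ziegler [Zi, §5] showed that the five listed inequalities describe the closed cone completely, provided the last one holds for all polyhedral (in his terminology, strongly regular) 3-spheres. ∎

## 6. The cubical lower bound theorem

We need the following simplicial statement. It is known [Gr, Ka, Ta], and it is also a special case of Theorem 4.1.

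**Lemma 6.1.** Let $L$ be a normal lattice of dimension $D\ge3$ whose facets are simplices. If a set $U$ of vertices is disjoint from some facet, then at least $D|U|$ edges meet $U$.

*Proof.* Subdivide that facet stellarly. This preserves normality and does not change the edges meeting $U$. Declare the vertices of $U$ free, put $\kappa=\hat1$ on all other vertices, and declare loose the edges with both ends in $U$. The new vertex is settled, and $\Phi$ is the number of edges meeting $U$ minus $D|U|$. Apply Theorem 4.1. ∎

**Proof of Theorem 1.4.** We first prove the bound on $f_1$. If $d=3$, then $f_1=2f_2$, so $f_1=2f_0-2\chi\ge2f_0-4$.

Let $d\ge4$. For a set $A$ of vertices, let $\mathcal N(A)$ be the set of vertices having a neighbour in $A$, and put
$$\Psi(A)=\sum_{u\in A}(\deg u-d)-|\mathcal N(A)|.$$
For the set $V$ of all vertices, $\Psi(V)=2f_1-(d+1)f_0$. So we must show that $\Psi(V)\ge-2^d$.

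If $A$ is the vertex set of a facet, then $|A|=2^{d-1}$ and
$$|\mathcal N(A)|\le2^{d-1}+\sum_{u\in A}(\deg u-d+1).$$
Hence $\Psi(A)\ge-2^d$.

*Claim.* Suppose that $A$ contains all vertices of a facet $F$. Let $v$ be a vertex of $F$, and let $U$ be the set of neighbours of $v$ outside $A$. Then $\Psi(A\cup U)\ge\Psi(A)$.

To prove the claim, for each vertex $w$ put
$$\omega(w)=|\{u\in U: u\text{ is adjacent to }w\}|-[w\in\mathcal N(U)\setminus\mathcal N(A)]\ \ge0 .$$
Then
$$\Psi(A\cup U)-\Psi(A)=\sum_w\omega(w)-d|U|.$$
We again sort the vertices $w$ according to $w\vee v$. Since $v\in\mathcal N(A)$, we have $\omega(v)=|U|$.

The lattice $\Lambda/v$ is simplicial of dimension $d-1\ge3$. Its vertices $vu$ with $u\in U$ avoid its facet $F/v$. By Lemma 6.1, there are at least $(d-1)|U|$ squares, with vertices $v,u,w,u'$ in cyclic order, in which $u$ or $u'$ lies in $U$.

In such a square, either both $u$ and $u'$ lie in $U$, or one lies in $U$ and the other in $A$. In both cases $\omega(w)\ge1$. Different squares give different vertices $w$, because the square is $w\vee v$. Thus $\sum_w\omega(w)\ge|U|+(d-1)|U|$, which proves the claim.

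Apply the claim at each vertex of $F$ in turn. The resulting set contains all vertices of every facet $F'$ that shares a $(d-2)$-face with $F$. Indeed, each vertex of the cube $F'$ lies in the shared face or is adjacent to a vertex of it. By Lemma 2.1(3), repeating this process reaches $V$ without decreasing $\Psi$. Hence $\Psi(V)\ge-2^d$, or equivalently
$$\sum_v(\deg v-d)\ge f_0-2^d.\tag{14}$$

For the other face numbers we use the lower bound theorem for simplicial normal pseudomanifolds [Ta]: the boundary of a stacked polytope has the fewest faces of each dimension among those with the same dimension and number of vertices. Applied to $\Lambda/v$, it gives
$$f_{i-1}(\Lambda/v)\ge\binom di+c_i(\deg v-d).$$
For $d=3$ this is a trivial equality. We have $\sum_vf_{i-1}(\Lambda/v)=2^if_i$, so summing over $v$ and using (14) proves the stated bounds.

Finally, the $d$-cube attains all the bounds. Stacked cubical polytopes arise from it by repeatedly gluing a combinatorial $d$-cube onto a facet. Each gluing adds $2^{d-1}$ vertices and increases $f_i$ by $2^{d-1-i}\bigl(\binom di+c_i\bigr)$, so equality is preserved. ∎
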